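\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\begin{center}
{\Large\bf Uniqueness and Lipschitz continuity for the Skorokhod problem in an orthant: exact criteria and undecidability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}: We determine, in every dimension, the reflection matrices for which the Skorokhod problem in an orthant has at most one solution for each continuous input. The reflected path is unique if and only if the matrix is column adequate and the oblique projections onto the faces have joint spectral radius at most one. The path and the pushing process are both unique if and only if the matrix is also nonsingular. The proof tests a Lyapunov seminorm only through its subgradients projected onto tangent spaces. A dual formula for the exact Lipschitz modulus of the Skorokhod map shows that the condition of Dupuis and Ishii is necessary as well as sufficient. Finally, we prove that in a fixed dimension no algorithm decides whether the Skorokhod map of a rational matrix is single-valued, and none decides whether it is Lipschitz continuous.

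\medskip
\noindent{\bf Keywords}: Skorokhod problem, dynamic complementarity problem, Lipschitz-like property relative to a set, projectional subgradient, joint spectral radius, undecidability.

\section{Introduction}

Let $R$ be a real $d\times d$ matrix with unit diagonal. Given a continuous input $x:[0,1]\to\R^d$, the Skorokhod problem in the orthant asks for continuous functions $z,y:[0,1]\to\R^d$ with
\begin{equation}\label{SP}
z=x+Ry\ge0,\qquad y(0)=0,\qquad y_i\ \mbox{nondecreasing},\qquad \int_0^1z_i\,dy_i=0\quad(i=1,\dots,d).
\end{equation}
It is also known as the dynamic complementarity problem, and it underlies the theory of reflected Brownian motion and of queueing networks in heavy traffic. A solution exists for every input with $x(0)\ge0$ if and only if $R$ is completely-$\mathcal S$ \cite{BE}.

Uniqueness is less well understood. Write $Q=\Id-R$. Uniqueness holds when the spectral radius $\rho(|Q|)$ is less than one \cite{HR,DI}. Mandelbaum \cite{Man} reduced the question to a differential inequality and showed that, in contrast with the static complementarity problem, it is not enough for $R$ to be a P-matrix; see also \cite{BE}. Bass and Burdzy \cite{BB1} completed the classification for $d=2$. For general $d$ they proved pathwise uniqueness for Brownian inputs in the critical case $\rho(|Q|)=1$. To our knowledge, no necessary and sufficient condition on $R$ has been available for $d\ge3$.

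For Lipschitz continuity of the map $x\mapsto z$, the standard sufficient condition is the existence of a certain convex set, due to Dupuis and Ishii \cite{DI}. Dupuis and Ramanan \cite{DR} dualized it by means of adjoint projections and constructed the set for important classes of data. The link between \eqref{SP} and the stability of products of projections goes back to Vladimirov, Kozyakin, Kuznetsov and Mandelbaum \cite{VKKM} and was developed in \cite{VEB,KV}. We know the note \cite{VKKM} only at second hand, and we claim no priority for this link or for the qualitative content of Section 3.

Our method has a parallel in the work of Meng, Li, Yao and Yang \cite{MLYY}. They showed that Lipschitz behavior relative to a convex set is decided by the projections of dual vectors onto tangent cones at all nearby points. The normal parts of these vectors are irrelevant, and the bound on the projections is the exact modulus. Their criterion was applied to static complementarity problems in \cite{YY}. It is finite-dimensional, but tangential projections also appear in our setting. When some coordinates of the difference of two solutions of \eqref{SP} vanish, the pushes in those coordinates have uncontrolled signs. But the difference then moves tangentially to a coordinate subspace, so only projected subgradients of a Lyapunov function matter. An oblique projection removes the uncontrolled terms altogether.

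In this paper we obtain from this observation an exact criterion for uniqueness in every dimension (Theorem \ref{crit}). It covers critical matrices for which the products of projections are unbounded, so that no Lyapunov norm exists. It settles the deterministic case $\rho(|Q|)=1$ for all $d$, and its proof extends the pathwise uniqueness theorem of \cite{BB1}. We then show that the criterion cannot be replaced by a finite test: uniqueness of $z$ and Lipschitz continuity are both undecidable in a fixed dimension (Theorem \ref{undec}). For arbitrary finite sets of matrices, the inequality ``joint spectral radius $\le1$'' was shown to be undecidable by Blondel and Tsitsiklis \cite{BT}. That result does not apply here, because each of our matrices differs from the identity by rank one and they may be applied in any order. Gamarnik and Katz \cite{GK} proved the undecidability of a different property of \eqref{SP}, the long-time stability of a path with a given initial state.

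Section 2 treats uniqueness. Section 3 computes the Lipschitz modulus. Section 4 combines the two criteria to prove undecidability.

We use the following notation. The $i$th unit vector is $e_i$, the vector of ones is $\one$, and $r_i=Re_i$. Paths carry the norm $\|x\|=\max_{t,i}|x_i(t)|$, with unit ball $\B$. The set of all $z$ that occur in solutions of \eqref{SP} is $\Gamma(x)$, and $X=\{x\mid\Gamma(x)\ne\emptyset\}$. The matrix $R$ is \emph{completely-$\mathcal S$} if each principal submatrix $R_{II}$ admits $u>0$ with $R_{II}u>0$. In that case $X$ is the closed convex set $\{x\mid x(0)\ge0\}$. The matrix $R$ is \emph{column adequate} if
\[
u_i(Ru)_i\le0\ \mbox{ for all } i\quad\Longrightarrow\quad Ru=0 .
\]
It is a P-matrix if and only if it is column adequate and nonsingular; see \cite{CPS}. For $I\subset\{1,\dots,d\}$ let $H_I=\{w\mid w_i=0\ \forall i\in I\}$. The projection onto $H_{\{i\}}$ along $r_i$ is
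\[
P_iw=w-w_ir_i .
\]
We write $\mathcal P$ for the set of all finite products of the $P_i$, including $\Id$, and
\[
\hat\rho(R)=\lim_{n\to\infty}\ \max_{i_1,\dots,i_n}\|P_{i_1}\cdots P_{i_n}\|^{1/n}
\]
for their joint spectral radius. By the Berger--Wang theorem \cite{BW}, $\hat\rho(R)\le1$ if and only if no matrix in $\mathcal P$ has an eigenvalue of modulus greater than one.

\section{The general case}

In this section $R$ is any matrix with unit diagonal. We first recall Mandelbaum's reduction. We then prove a necessary condition and a sufficient condition, and combine them.

\begin{definition}[deviation]
A deviation is a Lipschitz function $u:[0,1]\to\R^d$ with $u(0)=0$ and $(Ru)_i\,\dot u_i\le0$ a.e.\ for every $i$.
\end{definition}

\begin{lemma}[Mandelbaum's reduction \cite{Man}]\label{red}
\begin{description}
\item[(a)] Let $(z,y)$ and $(z',y')$ solve \eqref{SP} for inputs $x$ and $x'$. After a common change of time, $y$ and $y'$ are Lipschitz and $u=y-y'$ satisfies $(z_i-z_i')\dot u_i\le0$ a.e. In particular, $u$ is a deviation if $x=x'$.
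\item[(b)] Every deviation $u$ equals $y-y'$ for two solutions with the same input. These solutions satisfy $z-z'=Ru$.
\end{description}
\end{lemma}
\begin{proof}
(a) Use $t+\sum_i(y_i+y_i')(t)$, rescaled to $[0,1]$, as the new time. Then $(z_i-z_i')\dot u_i=-z_i\dot y_i'-z_i'\dot y_i\le0$ a.e.

(b) Take $y=\int\dot u^+$, $y'=\int\dot u^-$, $z=(Ru)^+$, $z'=(Ru)^-$ and $x=z-Ry=z'-Ry'$. The deviation inequality gives $z_i\dot y_i=z_i'\dot y_i'=0$ a.e.
\end{proof}

The second half of the next proof is a general form of the spiral counterexamples in \cite{Man,BE}.

\begin{theorem}[Necessity]\label{nec}
If $\Gamma(x)$ has at most one element for every $x$, then $R$ is column adequate and $\hat\rho(R)\le1$.
\end{theorem}
\begin{proof}
By Lemma \ref{red}(b), every deviation satisfies $Ru\equiv0$. If $\bar u_i(R\bar u)_i\le0$ for all $i$, then $u(t)=t\bar u$ is a deviation, so $R\bar u=0$. Thus $R$ is column adequate.

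Suppose that $\hat\rho(R)>1$. Then some $A\in\mathcal P$ has an eigenvalue $\lambda$ with $|\lambda|>1$. Choose an eigenvector $\zeta$ with ${\rm Re}\,\zeta\ne0$ and put $v^k={\rm Re}(\lambda^{-k}\zeta)$, so that $Av^{k+1}=v^k$. Join $v^{k+1}$ to $v^k$ by the polygonal line obtained by applying the factors of $A$ one at a time.

Along a segment from $w$ to $P_iw$, let $u_i$ change linearly by $-w_i$ and keep the other coordinates of $u$ fixed. The moving point $v$ then satisfies $dv=R\,du$. Its $i$th coordinate runs from $w_i$ to $0$, so $v_i\,du_i\le0$.

The variation of $u$ on the $k$th polygonal line is $O(|\lambda|^{-k})$. We may therefore concatenate these lines in order of decreasing $k$, starting from $u=v=0$, and parametrize proportionally to the arc length of $u$. The result is a deviation with $Ru(1)=v^0\ne0$, a contradiction.
\end{proof}

For the converse we need projections onto the subspaces $H_I$ that respect every Lyapunov function of the $P_i$. Let $\mathcal K$ be the closed convex hull of $\mathcal P$. It is closed under multiplication. The induction below is related to the stabilization of matrices by diagonal scaling \cite{FF}.

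\begin{lemma}[projections onto tangent spaces]\label{proj}
Let $R$ be column adequate. For every $I$ there is $\Pi_I\in\mathcal K$ such that $\Pi_Iw=w$ for $w\in H_I$ and $\Pi_Ir_i=0$ for $i\in I$.
\end{lemma}
\begin{proof}
We show by induction on $I$ that there is $J\subset I$ with the following properties. The space $L={\rm span}\{r_i\mid i\in J\}$ contains $r_i$ for all $i\in I$, we have $\R^d=H_J\oplus L$, and the projection $\Pi$ onto $H_J$ along $L$ belongs to $\mathcal K$. Since $H_I\subset H_J$, this suffices. For $I=\emptyset$ take $\Pi=\Id$.

Let $j\notin I$ and put $b=\Pi r_j$. Then $b=Ru$ for some $u$ supported on $J\cup\{j\}$ with $u_j=1$. As $b\in H_J$, we have $u_i(Ru)_i=0$ for $i\ne j$. If $b_j\le0$, column adequacy gives $b=0$. Then $r_j\in L$, and the same $J$ serves for $I\cup\{j\}$.

If $b_j>0$, put $\varepsilon=\min\{1,1/b_j\}$ and $C=(1-\varepsilon)\Id+\varepsilon\Pi P_j\in\mathcal K$. For $w\in H_J$ we have $Cw=w-\varepsilon w_jb\in H_J$, and the $j$th coordinate is multiplied by $1-\varepsilon b_j\in[0,1)$. Hence $C^kw\to w-(w_j/b_j)b$. It follows that $\lim_kC^k\Pi\in\mathcal K$ is the projection onto $H_{J\cup\{j\}}$ along $L+\R r_j$.
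\end{proof}

\begin{theorem}[Sufficiency]\label{suf}
Let $\hat\rho(R)\le1$, let $u$ be a deviation, and put $v=Ru$. Then $v\equiv0$ under either of the following conditions:
\begin{description}
\item[(i)] $R$ is column adequate;
\item[(ii)] for every $i$, $\dot u_i=0$ a.e.\ on $\{t\mid v_i(t)=0\}$.
\end{description}
\end{theorem}
\begin{proof}
We start with a standard construction; compare \cite{Els}. For a proper $\mathcal P$-invariant subspace $E$, let
\[
E^+=\Big\{w\ \Big|\ \sup_{A\in\mathcal P}{\rm dist}(Aw,E)<\infty\Big\}.
\]
This is an invariant subspace containing $E$. Suppose that $E^+=E$. Then for each unit vector of $\R^d/E$, some $A\in\mathcal P$ maps it to a vector of norm greater than $2$. By compactness finitely many $A$ suffice, say with at most $L$ factors each. Iterating, we find products of at most $kL$ factors with norm at least $2^k$, contrary to $\hat\rho(R)\le1$. So $E^+\ne E$, and we obtain a chain
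\[
\{0\}=E_0\subset E_1\subset\dots\subset E_s=\R^d,\qquad E_k=E_{k-1}^+ .
\]

It is enough to show that if $v$ takes its values in $E_k$ with $k\ge1$, then it takes its values in $E_{k-1}$. On $E_k$ define
\[
N(w)=\sup_{A\in\mathcal P}{\rm dist}(Aw,E_{k-1}).
\]
This is a finite seminorm with kernel $E_{k-1}$. Every matrix in $\mathcal K$ maps $E_k$ into itself and does not increase $N$. Since $N\circ v$ is Lipschitz and $v(0)=0$, it remains to prove that $(N\circ v)'\le0$ a.e.

Fix $t\in(0,1)$ and let $I=\{i\mid v_i(t)=0\}$. For almost every $t$, the functions $u$ and $N\circ v$ are differentiable at $t$, the inequalities $v_i\dot u_i\le0$ hold, and $\dot v\in H_I$. The last property holds because the derivative of a Lipschitz function vanishes a.e.\ on its zero set. At such a time put
\begin{equation}\label{eta}
h=\sum_{j\notin I}\dot u_jr_j=\sum_{j\notin I}\Big(-\frac{\dot u_j}{v_j}\Big)(P_jv-v)\in E_k .
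\end{equation}
The coefficients in the second sum are nonnegative. Let $\Pi=\Pi_I$ in case (i) and $\Pi=\Id$ in case (ii). In case (i), $\dot v=\Pi\dot v=\Pi h$, because $\Pi$ annihilates $r_i$ for $i\in I$. In case (ii), $\dot v=h$ for almost every $t$. So in both cases
\[
\Pi v=v\qquad\mbox{and}\qquad\dot v=\Pi h .
\]

Let $p$ be a subgradient of $N$ at $v(t)$, that is, a linear functional on $E_k$ with $p\le N$ and $p(v(t))=N(v(t))$. The function $N\circ v-p\circ v$ has a minimum at $t$, so $(N\circ v)'(t)=p(\dot v)$. The projected subgradient $\tilde p=p\circ\Pi$ again satisfies $\tilde p\le N$ and $\tilde p(v)=N(v)$. Therefore
\[
\tilde p(P_jv-v)\le N(P_jv)-N(v)\le0\qquad\mbox{for all }j .
\]
By \eqref{eta}, $p(\dot v)=\tilde p(h)\le0$.
\end{proof}

\begin{theorem}[uniqueness criterion]\label{crit}
Let $R$ have unit diagonal.
\begin{description}
\item[(a)] The path $z$ in \eqref{SP} is unique for every $x\in X$ if and only if $R$ is column adequate and $\hat\rho(R)\le1$.
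\item[(b)] The pair $(z,y)$ is unique for every $x\in X$ if and only if $R$ is a P-matrix and $\hat\rho(R)\le1$.
\end{description}
\end{theorem}
\begin{proof}
Part (a) follows from Lemma \ref{red}(a) and Theorems \ref{nec} and \ref{suf}. If $R$ is nonsingular, then $x$ and $z$ determine $y$. If $R\bar u=0$ with $\bar u\ne0$, the deviation $t\bar u$ yields two solutions with $y\ne y'$. This gives (b).
\end{proof}

\begin{corollary}[the critical case in every dimension]\label{critical}
Let $\rho(|Q|)\le1$. Then $\hat\rho(R)\le1$. Hence $z$ is always unique if and only if $R$ is column adequate, and $(z,y)$ is always unique if and only if $R$ is a P-matrix. If $Q$ is irreducible, then $z$ is always unique.
\end{corollary}
\begin{proof}
For $\varepsilon>0$ choose $h>0$ with $|Q|^Th\le(1+\varepsilon)h$. Each $P_i$ has norm at most $1+\varepsilon$ with respect to $\sum_jh_j|w_j|$. So $\hat\rho(R)\le1$.

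Now let $Q$ be irreducible, and let $u\ne0$ satisfy $u_i(Ru)_i\le0$ for all $i$. Then $u_i^2\le u_i(Qu)_i$, so $|u|\le|Q||u|$. Pairing with a positive left Perron vector gives $|u|=|Q||u|$, and irreducibility gives $|u|>0$. Thus $u_i^2\le u_i(Qu)_i\le|u_i|(|Q||u|)_i=u_i^2$ for all $i$, and $Ru=0$.
\end{proof}

For Brownian inputs column adequacy is not needed. By Corollary \ref{critical}, the next result contains the pathwise uniqueness theorem of \cite{BB1}.

\begin{corollary}[pathwise uniqueness]\label{path}
Let $R$ be completely-$\mathcal S$ with $\hat\rho(R)\le1$. Let $x$ be a Brownian motion with respect to some filtration, with constant drift, nondegenerate covariance and $x(0)\ge0$. Then any two adapted solutions of \eqref{SP} coincide almost surely.
\end{corollary}
\begin{proof}
Reiman and Williams \cite{RW} proved that an adapted solution satisfies $\int1_{\{z_i=0\}}\,dy_j=0$ a.s.\ for $i\ne j$. Fix a sample path on which this holds for both solutions, and change time as in Lemma \ref{red}(a). Put $u=y-y'$ and $v=z-z'$.

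At almost every time with $v_i=0$ and $\dot u_i\ne0$, we have $z_i=z_i'=0$. Hence $\dot y_j=\dot y_j'=0$ for $j\ne i$, and so $\dot v_i=\dot u_i\ne0$. Since $\dot v_i=0$ a.e.\ on $\{v_i=0\}$, these times form a null set. Thus condition (ii) of Theorem \ref{suf} holds and $v\equiv0$. Condition (ii) then gives $u\equiv0$.
\end{proof}

The following two matrices show phenomena that do not occur in the plane.

\begin{example}\rm
The matrices
\[
R_1=\begin{pmatrix}1&1&0\\1&1&0\\1&0&1\end{pmatrix},\qquad
R_2=\begin{pmatrix}1&1&0&0\\-1&1&0&0\\-1&0&1&1\\0&0&-1&1\end{pmatrix}
\]
are completely-$\mathcal S$ and have $\rho(|Q|)=1$. The first is not column adequate, as $u=(1,-1,0)$ shows. So $z$ is not unique for some continuous input, although pathwise uniqueness holds for Brownian inputs. The second is a P-matrix, so $(z,y)$ is always unique. Yet $P_2P_4P_3P_1$ maps $(a,0,b,0)$ to $-(a,0,a+b,0)$. Hence $\mathcal P$ is unbounded, and no norm is nonincreasing under all the $P_i$.
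\end{example}

\section{Adjoint runs and relative Lipschitzian continuity}

We now give the counterpart for $\Gamma$ of the modulus formula in \cite{MLYY}. The dual vectors are projected once at each contact with a face, by the adjoint projections used in \cite{DR}.

\begin{definition}[adjoint runs]
For $p\in\R^d$ and indices $i_1,\dots,i_n$, the adjoint run from $p$ is
\[
p^0=p,\qquad p^k=P_{i_k}^Tp^{k-1}=p^{k-1}-\la p^{k-1},r_{i_k}\ra e_{i_k}.
\]
Its length is $\sum_k|\la p^{k-1},r_{i_k}\ra|$. The supremum of the lengths of all runs from $p$ is denoted by $\Lambda(p)$.
\end{definition}

The function $\Lambda$ is subadditive and absolutely homogeneous, and
\begin{equation}\label{bell}
\Lambda(p)\ge|\la p,r_i\ra|+\Lambda(P_i^Tp)\qquad\mbox{for all }p\mbox{ and }i .
\end{equation}
As in \cite{MLYY}, $\Gamma$ has the Lipschitz-like property relative to $X$ at $0$ for $0$ if there are neighborhoods $U,W$ of $0$ and $\kappa\ge0$ such that
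\[
\Gamma(x')\cap W\subset\Gamma(x)+\kappa\|x-x'\|\B\qquad\mbox{for all }x,x'\in X\cap U .
\]

\begin{theorem}[Lipschitz criterion and exact modulus]\label{lip}
The following are equivalent:
\begin{description}
\item[(a)] $\Gamma$ has the Lipschitz-like property relative to $X$ at $0$ for $0$.
\item[(b)] $\Gamma$ is single-valued and Lipschitz continuous on $X$.
\item[(c)] $\Lambda$ is finite on $\R^d$.
\item[(d)] (Dupuis--Ishii condition) There is a compact convex set $K$ with $0\in{\rm int}\,K$ such that $\la p,r_i\ra=0$ whenever $p$ is normal to $K$ at a point $w$ with $|w_i|<1$.
\end{description}
The best constant in both (a) and (b) is $1+\max_j\Lambda(e_j)$.
\end{theorem}
\begin{proof}
Clearly (b) implies (a) with the same constant. The implication (d) $\Rightarrow$ (b) is \cite[Theorem 2.2]{DI}.

[(a) $\Rightarrow$ (c)] We first note that a solution $(z,y)$ that never has two vanishing coordinates is the only solution for its input. Suppose that another solution agrees with it up to time $t_0$. For a short time after $t_0$, only one coordinate $i$ can vanish in either solution. The difference $u$ of the pushing processes is then supported on $i$ and satisfies $u_i\,du_i\le0$, so it remains zero.

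Fix $j$ and a run from $p^0=e_j$, and put $c_k=-{\rm sign}\la p^{k-1},r_{i_k}\ra$. We build piecewise linear inputs $x,x'$ together with their solutions. Write $\Delta=x-x'$ and $w=R(y-y')$, so that $z-z'=\Delta+w$. Start from $x(0)=x'(0)=L\one$ with $L$ large. For $k=n,\dots,1$, with $i=i_k$, carry out three steps:
\begin{enumerate}
\item Move $x$ alone until $\Delta=c_ke_i$.
\item Decrease $x_i$ and $x_i'$ at the same rate until $z_i=z_i'=0$.
\item Translate both inputs together until $z'=L\one$.
\end{enumerate}
Finally, move $x$ alone until $\Delta=e_j$.

Pushing occurs only in step 2. There $w$ changes by a multiple of $r_i$ and ends with $w_i=-c_k$. So $w$ is replaced by $P_iw-c_kr_i$. The amounts of pushing do not depend on $L$. Hence, for large $L$, no two coordinates of $z$ or of $z'$ vanish together, and $\Gamma(x)=\{z\}$, $\Gamma(x')=\{z'\}$. We have $\|x-x'\|=1$, and at the final time
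\[
z_j-z_j'=1-\sum_kc_k\la e_j,P_{i_1}\cdots P_{i_{k-1}}r_{i_k}\ra=1+\sum_k|\la p^{k-1},r_{i_k}\ra| .
\]
Multiplying all paths by a small positive number places them in $U$ and $W$. Therefore $\kappa\ge1+\Lambda(e_j)$ for every $j$, and (c) follows by subadditivity.

[(c) $\Rightarrow$ (b)] Now $\Lambda$ is a seminorm with kernel $\ker R^T$. Hence $N(w)=\max\{\la p,w\ra\mid\Lambda(p)\le1\}$ is a norm on the range of $R$. Take two solutions, change time as in Lemma \ref{red}(a), and put $u=y-y'$, $w=Ru$ and $\delta=\|x-x'\|$.

Consider a time at which $\lambda:=N(w)>\delta$, and let $p$ attain the maximum in the definition of $N(w)$. By \eqref{bell},
\[
\lambda=\la P_i^Tp,w\ra+w_i\la p,r_i\ra\le\lambda\big(1-|\la p,r_i\ra|\big)+w_i\la p,r_i\ra .
\]
So if $\la p,r_i\ra\ne0$, then $w_i$ has the same sign as $\la p,r_i\ra$ and $|w_i|\ge\lambda>\delta$. Then $z_i-z_i'$ has that sign as well. At almost every such time, Lemma \ref{red}(a) gives
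\[
(N\circ w)'=\la p,\dot w\ra=\sum_i\dot u_i\la p,r_i\ra\le0 .
\]
Hence $N(w)\le\delta$ at all times, and $|z_j-z_j'|\le(1+\Lambda(e_j))\delta$.

[(c) $\Rightarrow$ (d)] Let $\tilde\Lambda(p)$ be the supremum, over all runs from $p$ including the empty one, of the length plus $\|p^n\|_1$. Then $\|p\|_1\le\tilde\Lambda(p)\le\|p\|_1+2\Lambda(p)$, and $\tilde\Lambda$ is a norm satisfying \eqref{bell}. The compact convex set $K$ with support function $\tilde\Lambda$ therefore has $0$ in its interior and satisfies $P_iK+[-1,1]r_i\subset K$. If $w\in K$ and $|w_i|<1$, then $w$ lies in the relative interior of the segment $P_iw+[-1,1]r_i\subset K$. Every normal at $w$ is thus orthogonal to $r_i$.
\end{proof}

\section{Firing games and undecidability}\label{sec4}

We now encode a switched linear system in a reflection matrix. The difficulty is that an adjoint run may apply the projections in any order. We design a game in which leaving the intended order makes masses of opposite signs cancel, and this costs more than can ever be gained.

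Let $n\ge2$ and let $\Sigma$ be an alphabet with $m\ge2$ letters. Consider rational $n\times n$ matrices $M_\sigma$ and rational vectors $c_\sigma,\xi\in\R^n$, for $\sigma\in\Sigma$, such that
\begin{equation}\label{data}
\begin{array}{c}
M_\sigma\one=M_\sigma^T\one=0,\qquad\la c_\sigma,\one\ra=\la\xi,\one\ra=0,\\[2mm]
|(M_\sigma)_{lj}|\le\dfrac1{64n},\qquad\|c_\sigma\|_\infty\le1,\qquad\|\xi\|_\infty\le\dfrac1{2n}.
\end{array}
\end{equation}
In this section $|\nu|$ denotes the $\ell_1$-norm of a vector $\nu$. Define
\[
\Phi(\nu)=\max_{\sigma_0,\sigma_1,\dots}\ \sum_{t\ge0}\la c_{\sigma_t},M_{\sigma_{t-1}}\cdots M_{\sigma_0}\nu\ra .
\]
The series converges uniformly in the sequence of letters, so the maximum is attained. Moreover, for all $\nu$, all $\sigma$ and all $s\in\R$,
\begin{equation}\label{Phi}
|\Phi(\nu)|\le2|\nu|,\qquad\Phi(\nu+s\one)=\Phi(\nu),\qquad\la c_\sigma,\nu\ra+\Phi(M_\sigma\nu)\le\Phi(\nu).
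\end{equation}
Put
\[
J=\frac{\one\one^T}n,\qquad A_\sigma=\frac J4+8M_\sigma,\qquad B=\frac{\Id+J}8,\qquad\eta=\frac1{256n^3m}.
\]
The matrices $A_\sigma$ and $B$ have column sums $1/4$ and entries at least $1/(8n)$, and $BA_\sigma=J/16+M_\sigma$. They map $\R^n_+$ into the cone
\[
\mathcal C=\{\nu\mid\nu_j\ge|\nu|/(2n)\mbox{ for all }j\}.
\]

\begin{definition}[the firing game]\label{game}
The nodes are $a_1,\dots,a_n$, $b_1,\dots,b_n$ and the flags $f_\tau$, $\tau\in\Sigma$. A state $\mu$ assigns a real mass to each node. A move has a node $k$, a deposit vector $q$ and a rate $s$. It pays $s|\mu_k|$ and replaces $\mu$ by $\mu-\mu_ke_k+\mu_kq$. The moves are as follows, unlisted entries of $q$ being zero.
\begin{itemize}
\item At $a_j$ there is one move for each letter $\sigma$. It deposits $(A_\sigma)_{lj}$ on each $b_l$, $1/(4m)$ on $f_\sigma$, and $-1/(4m)$ on every other flag. Its rate is $1/2+\eta(c_\sigma)_j$.
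\item At $b_j$ there is one move. It deposits $-B_{lj}$ on each $a_l$. Its rate is $3/4$.
\item At $f_\tau$ there is one move for each $\varepsilon=\pm1$. It deposits $\varepsilon/(4n)$ on each $b_l$ and $-\varepsilon/(4n)$ on each $a_l$. Its rate is $1/2$.
\end{itemize}
The value $V(\mu)$ is the supremum of the total payment over all finite sequences of moves from $\mu$.
\end{definition}

We write $\nu^a$ and $\nu^b$ for the states that carry $\nu\in\R^n$ on the $a$-nodes and on the $b$-nodes respectively, and zero elsewhere.

\begin{lemma}[value of the game]\label{value}
$V$ is a norm, and $V(\nu^a)=|\nu|+\eta\Phi(\nu)$ for all $\nu\in\mathcal C$. This value is the limit of the payments of plays whose final states tend to zero.
\end{lemma}
\begin{proof}
For a move from $\mu$ to $\mu'$, define its \emph{loss} by
\[
\ell=|\mu|-(1-|q|)|\mu_k|-|\mu'| .
\]
It equals $2\sum\min\{|\mu_l|,|\mu_kq_l|\}$, summed over the nodes $l$ at which $\mu_l$ and $\mu_kq_l$ have opposite signs. In particular $\ell\ge0$. Every move has $|q|\le1/2$, so the sum of the fired masses $|\mu_k|$ over a play from $\mu$ is at most $2|\mu|$. Every rate differs from $1-|q|$ by at most $\eta$. Hence any play from $\mu$ satisfies
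\begin{equation}\label{crude}
\mbox{total payment}\le(1+2\eta)|\mu|-\mbox{total loss}.
\end{equation}
The payment of a fixed sequence of moves is a seminorm in $\mu$, and the rates are positive. So $V$ is a norm.

\emph{Lower bound.} From $\nu^a$, fire all $a$-nodes with one letter $\sigma$. Then fire each flag with $\varepsilon$ equal to the sign of its mass, and then fire all $b$-nodes. No loss occurs. The new state is $-(\nu')^a$, where $\nu'\in\mathcal C$, $\nu'-M_\sigma\nu\in\R\one$ and $|\nu'|\le|\nu|/2$. The payment is $|\nu|-|\nu'|+\eta\la c_\sigma,\nu\ra$. The game is symmetric under $\mu\mapsto-\mu$, so we can repeat this along a maximizing sequence of letters. The states tend to zero and the payments tend to $|\nu|+\eta\Phi(\nu)$.

\emph{Upper bound.} Call a state \emph{basic} if it is $\nu^a$ or $\nu^b$ with $\nu\in\mathcal C$, or if it is supported on one flag. On basic states define
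\[
W(\nu^a)=|\nu|+\eta\Phi(\nu),\qquad W(\nu^b)=|\nu|+\eta\Phi(B\nu),\qquad W(te_{f_\tau})=|t| .
\]
By \eqref{Phi}, $W(\mu)\ge(1-2\eta)|\mu|$. So by \eqref{crude}, a play from a basic state $\mu$ pays at most $W(\mu)$ if one of its moves has loss at least
\[
4\eta|\mu|=\frac{|\mu|}{64n^3m}.
\]
We call such a move \emph{fatal}. Let $D\ge0$ be the least constant such that $V(\mu)\le W(\mu)+D|\mu|$ for all basic $\mu$. It is finite by \eqref{crude}. We show that $D/2$ has the same property, which forces $D=0$. By homogeneity let $|\mu|=1$. We discard moves at empty nodes, and we prolong a play whenever needed, which does not lower its payment.

\emph{Case $\mu=\nu^a$.} The first move fires an $a$-node with some letter $\sigma$. Suppose that at least one and fewer than $n$ moves have been made, all at $a$-nodes with the letter $\sigma$. Then some $a$-node still has mass at least $1/(2n)$, and every $b$-node has mass at least $1/(16n^2)$. Every flag has mass of absolute value at least $1/(8nm)$, and the mass of $f_\sigma$ is positive. Any next move of a different kind is fatal:
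\begin{itemize}
\item Firing an $a$-node with another letter loses at least $2/(8nm)$ at $f_\sigma$.
\item Firing a $b$-node loses at least $2/(128n^3)$ at a remaining $a$-node.
\item Firing a flag puts negative mass either on all $a$-nodes or on all $b$-nodes, and loses at least $2/(32n^2m)$.
\end{itemize}
So we may assume that the first $n$ moves fire all $a$-nodes with the letter $\sigma$. They pay $1/2+\eta\la c_\sigma,\nu\ra$. They leave $(A_\sigma\nu)^b$, of mass $1/4$, together with flags of total absolute mass $1/4$. By subadditivity of $V$, the rest of the play pays at most $1/2+\eta\Phi(BA_\sigma\nu)+D/2$. Since $\Phi(BA_\sigma\nu)=\Phi(M_\sigma\nu)$, \eqref{Phi} bounds the total by $W(\mu)+D/2$.

\emph{Case $\mu=\nu^b$.} Suppose that at least one and fewer than $n$ moves have been made, all at $b$-nodes. The flags are empty, every $a$-node has mass at most $-1/(16n^2)$, and some $b$-node has mass at least $1/(2n)$. Firing an $a$-node loses at least $2/(128n^3)$ at that $b$-node, so it is fatal. We may therefore assume that the first $n$ moves fire all $b$-nodes. They pay $3/4$ and leave $-(B\nu)^a$. The total is at most $1+\eta\Phi(B\nu)+D/4$.

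\emph{Case of one flag.} The first move pays $1/2$ and leaves $\pm(\one^b-\one^a)/(4n)$. Since $\Phi$ vanishes on $\R\one$, subadditivity bounds the total by $1+D/2$.
\end{proof}

We now feed the payments back into the game. Put $\bar\nu=\one/n+\xi$. Then $\bar\nu\in\mathcal C$ and $|\bar\nu|=1$, so
\[
\gamma:=V(\bar\nu^a)=1+\eta\Phi(\xi).
\]
Add a new node $0$. Replace each move of Definition \ref{game} by two copies, which in addition deposit $+s$ and $-s$ respectively on node $0$. Add one move at node $0$, with deposit vector $-\bar\nu^a$. This gives $d=1+2(nm+n+2m)$ moves. Let move $i$ have node $k(i)$ and full deposit vector $q^i$, and define
\begin{equation}\label{R}
R_{ij}=\la e_{k(i)}-q^i,\,e_{k(j)}\ra .
\end{equation}
No move deposits on its own node, so $R$ has unit diagonal.

\begin{proposition}[simulation]\label{sim}
The rational matrix \eqref{R} is completely-$\mathcal S$ and column adequate. Its Skorokhod map is single-valued if and only if $\Phi(\xi)\le0$. It is single-valued and Lipschitz continuous if and only if $\Phi(\xi)<0$.
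\end{proposition}
\begin{proof}
For $u\in\R^d$ put $\omega_k=\sum_{k(i)=k}u_i$. Then $(Ru)_i=\omega_{k(i)}-\la q^i,\omega\ra$.

\emph{Completely-$\mathcal S$.} Given a set $I$ of moves, choose $u$ positive on $I$ and zero elsewhere, so that $\omega_k=1$ at the nodes $k\ne0$ used by $I$, and $\omega_0=1/2$ if $I$ uses node $0$. For $i\in I$ with $k(i)\ne0$ we get $(Ru)_i\ge1-\frac12-\frac34\cdot\frac12>0$. If $I$ contains the move at node $0$, its coordinate of $Ru$ is at least $1/2$.

\emph{Column adequacy.} Let $u_i(Ru)_i\le0$ for all $i$. It suffices to show that $\omega=0$. If $\omega_k\ne0$, some move $i$ at $k$ has $u_i\omega_k>0$, and then $\omega_k^2\le\omega_k\la q^i,\omega\ra$. So for every node $k$ there are a move $i$ at $k$ and $\theta_k\in[0,1]$ with
\begin{equation}\label{theta}
\omega_k=\theta_k\la q^i,\omega\ra .
\end{equation}
Let $\beta=\max_{k\ne0}|\omega_k|$. If $\omega_0=0$, then \eqref{theta} gives $\beta\le\beta/2$, so $\omega=0$.

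Otherwise rescale $u$ so that $\omega_0=1$. At a node attaining $\beta$, \eqref{theta} gives $\beta\le|q|\beta+1-|q|+\eta$, where $q$ is the deposit vector of Definition \ref{game}. Hence $\beta\le1+2\eta$. At node $0$, \eqref{theta} gives $-\sum_j\bar\nu_j\omega_{a_j}\ge1$. Since $\bar\nu_j\ge1/(2n)$, these two facts imply
\[
\omega_{a_j}\le-1+4n\eta<0\qquad\mbox{for all }j .
\]
Then \eqref{theta} at the $b$-nodes gives $\omega_{b_l}\ge-3/4$. Finally, \eqref{theta} at the $a$-nodes gives
\[
\omega_{a_j}\ge-\Big(\frac3{16}+\frac{1+2\eta}4+\frac12+\eta\Big)=-\frac{15}{16}-\frac{3\eta}2 .
\]
The two bounds on $\omega_{a_j}$ are incompatible, because $(4n+\frac32)\eta<\frac1{16}$.

\emph{Adjoint runs are plays.} To $p\in\R^d$ associate the state $\sum_ip_i(e_{k(i)}-q^i)$ of the extended game. Its mass at node $k(j)$ is $\la p,r_j\ra$. So applying $P_j^T$ to $p$ performs move $j$ on the state, and the length of a run is the total absolute mass fired. The map from $p$ to the state is onto. Indeed, its range contains $e_0$, by subtracting the two copies of a move, and the vectors $e_k-q$ with $|q|\le1/2$ span the remaining coordinates.

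Write a state as $(\mu_0,\mu)$, where $\mu$ is a state of the original game. For $0<\lambda\le1$ put $N_\lambda=\lambda|\mu_0|+V(\mu)$. By the definition of $V$ and the triangle inequality:
\begin{itemize}
\item a move at $k\ne0$ with rate $s$ lowers $N_\lambda$ by at least $(1-\lambda)s|\mu_k|$;
\item the move at node $0$ lowers $N_\lambda$ by at least $(\lambda-\gamma)|\mu_0|$.
\end{itemize}

If $\gamma\le1$, then $N_1$ never increases. The fired masses are then bounded, so adjoint runs grow at most linearly and $\hat\rho(R)\le1$. By Theorem \ref{crit}, $\Gamma$ is single-valued. If $\gamma<1$, take $\gamma<\lambda<1$. The total fired mass is then at most a constant times the initial value of $N_\lambda$. So $\Lambda$ is finite, and $\Gamma$ is Lipschitz by Theorem \ref{lip}.

Now let $\gamma\ge1$. Starting from $e_0$, fire node $0$. Then follow the plays of Lemma \ref{value} from $-\bar\nu^a$, always choosing the copy of a move that adds positive mass to node $0$. This gives a sequence of products of moves, that is, of linear maps $T_t$, with $T_te_0\to\gamma e_0$. The $T_t$ are uniformly bounded, since only their first factor can increase $N_1$.

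If $\gamma>1$, every limit point of $(T_t)$ has the eigenvalue $\gamma$. So some $T_t$ has spectral radius greater than one. Hence $\hat\rho(R)>1$, and $\Gamma$ is not single-valued. If $\gamma=1$, then $T_t^ke_0\to e_0$ as $t\to\infty$ for each fixed $k$. Repeating $T_t$ therefore gives plays from $e_0$ that fire an arbitrarily large total mass at node $0$. So $\Lambda$ is not finite, and $\Gamma$ is not Lipschitz.
\end{proof}

It remains to choose the switched system. We use Post's correspondence problem in the following standard form. Apply the reduction of the halting problem in \cite[Section 8.5]{HU} to one universal Turing machine, and code the symbols by blocks of equal length. This gives a fixed finite list of pairs $(g_\sigma,h_\sigma)$ of nonempty words over $\{1,2\}$ for which it is undecidable, given a starting pair $(g_*,h_*)$, whether
\begin{equation}\label{pcp}
g_*g_{\sigma_1}g_{\sigma_2}\cdots=h_*h_{\sigma_1}h_{\sigma_2}\cdots
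\end{equation}
holds for some finite sequence of letters. Deleting the pairs that treat the halting state gives a second fixed list. For that list, \eqref{pcp} has an infinite solution exactly when the machine never halts, so this question is undecidable too; see also \cite{Ruo}. The encoding by squared differences below is a familiar device from the theory of probabilistic automata \cite{Paz}.

\begin{theorem}[undecidability]\label{undec}
There is $d_0$ such that for each $d\ge d_0$, neither of the following can be decided by an algorithm whose input is a rational, completely-$\mathcal S$, column adequate $d\times d$ matrix with unit diagonal:
\begin{description}
\item[(a)] whether $\Gamma$ is single-valued;
\item[(b)] whether $\Gamma$ is Lipschitz continuous, or equivalently whether the Dupuis--Ishii condition holds.
\end{description}
Problem (b) remains undecidable for matrices whose Skorokhod map is known to be single-valued.
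\end{theorem}
\begin{proof}
For a finite or infinite word $g$ over $\{1,2\}$, let $[g]$ be the number in $[0,1)$ whose digits in base $1000$ are $g$. Distinct words give distinct numbers. After finitely many letters, let $g$ and $h$ be the two sides of \eqref{pcp}, and put
\[
\delta=[g]-[h],\qquad\alpha=1000^{-{\rm length}(g)},\qquad\beta=1000^{-{\rm length}(h)} .
\]
The next letter $\sigma$ changes $\delta$ to $\delta'=\delta+\alpha[g_\sigma]-\beta[h_\sigma]$. It multiplies $\alpha$ and $\beta$ by constants that are at most $1/1000$. Consider the vector
\[
\zeta=(\delta\alpha,\ \delta\beta,\ \alpha^2,\ \alpha\beta,\ \beta^2,\ \alpha^2\beta^2,\ \zeta_7),
\]
where $\zeta_7$ equals $\delta^2$ for the starting pair and is set to $0$ by every letter. The letter $\sigma$ acts on $\zeta$ by a rational matrix $M_\sigma$ with entries of absolute value at most $1/1000$. The quantity $\delta^2-\delta'^2-\zeta_7$ is a rational linear function of $\zeta$, which we write as $\la c_\sigma,\zeta\ra$. These rewards telescope: after one or more letters their sum is minus the square of the current $\delta$.

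For (b), use the second list. The maximal total reward is $-\min\delta_\infty^2$, where $\delta_\infty$ is the limit of $\delta$ along an infinite sequence of letters. It is never positive, and it is zero exactly when \eqref{pcp} has an infinite solution.

For (a), use the first list and add a stop letter, with matrix $0$ and reward $\frac12\alpha^2\beta^2-\zeta_7$. A sequence that never stops earns at most $0$. A sequence that stops earns $\frac12\alpha^2\beta^2-\delta^2$. If $\delta\ne0$, then $|\delta|\ge\min\{\alpha,\beta\}\ge\alpha\beta$. So the maximal total reward is positive exactly when \eqref{pcp} has a finite solution.

To obtain \eqref{data} with $n=14$, replace $M_\sigma$, $c_\sigma$ and the initial vector $\zeta$ by
\[
\frac12\begin{pmatrix}M_\sigma&-M_\sigma\\-M_\sigma&M_\sigma\end{pmatrix},\qquad
\varepsilon\begin{pmatrix}c_\sigma\\-c_\sigma\end{pmatrix},\qquad
\xi=\varepsilon\begin{pmatrix}\zeta\\-\zeta\end{pmatrix},
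\]
with a small rational $\varepsilon>0$. All total rewards are multiplied by $2\varepsilon^2$. Proposition \ref{sim} now reduces the two correspondence problems to (a) and (b), in dimensions that do not depend on the starting pair. In the reduction to (b) we always have $\Phi(\xi)\le0$, so $\Gamma$ is single-valued. Larger dimensions are reached by taking the direct sum of $R$ with an identity matrix.
\end{proof}

\section{Conclusions}

Projecting subgradients onto the tangent spaces along which two solutions can separate leads to a complete description of uniqueness for the Skorokhod problem in an orthant. The static condition, column adequacy, has to be supplemented by exactly one dynamic condition, $\hat\rho(R)\le1$. Lipschitz continuity is equivalent to a uniform bound on the lengths of adjoint runs, and that bound gives the exact modulus. In high dimension neither property admits a finite test. In particular, neither can be described by finitely many polynomial inequalities with rational coefficients, as uniqueness can in the plane.

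Two questions are not settled here. The matrices of Section \ref{sec4} have repeated columns, so we do not know whether the condition $\hat\rho(R)\le1$ is decidable within the class of P-matrices. Also, Corollary \ref{path} gives only a sufficient condition for Brownian inputs. Pathwise uniqueness is known to fail for some matrices with $\hat\rho(R)>1$ \cite{BB2}, and we have not determined the exact boundary.

\end{document}
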